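\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\def\F{\mathbf F}\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\R{\mathbf R}
\def\m{\mathfrak m}\def\Oo{\mathcal O}
\def\RV{\mathrm{RV}}\def\ini{\operatorname{in}}\def\Gal{\operatorname{Gal}}
\def\NTP{\ensuremath{\mathrm{NTP}_2}}\def\TP{\ensuremath{\mathrm{TP}_2}}
\def\ol{\overline}

\begin{document}
\title{HENSELIAN FIELDS WITH DEFECT AND THE TREE PROPERTY OF THE SECOND KIND}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Henselian fields, Defect, Artin-Schreier extensions, \NTP}
\subjclass[2020]{03C45, 03C60, 12J20}

\begin{abstract}
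We characterize the henselian valued fields $K$ of characteristic $p>0$ whose theory is \NTP. They are those for which the number of Artin-Schreier extensions of a finite extension is bounded in terms of its degree, and the tree property of the second kind occurs neither in the residue field nor in the value group, both taken with all the subsets which $K$ defines in them. The main tool lifts Galois equivariant embeddings of initial forms to equivariant embeddings of valued fields, in any rank and in the presence of defect.

We then prove that if the wild ramification of $K$ is bounded, these conditions just say that the residue field is \NTP. Thus an algebraic extension of $\F_q((t))$ is \NTP\ exactly when it has finitely many separable extensions of each degree, and there are \NTP\ perfectoid fields which are not defectless. This disproves a conjecture of Anscombe and Boissonneau. An example shows that in general the induced structure cannot be replaced by the pure residue field and value group.
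\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Since the work of Ax, Kochen and Ershov one expects a henselian valued field to be no more complicated than its residue field and its value group, as long as wild ramification does not interfere. This paper determines how much wild ramification is compatible, in positive characteristic, with the absence of the tree property of the second kind.

Let us recall the terms. In a saturated structure, an \emph{inp-pattern} of depth $\lambda$ in a type-definable set $Z$ is an array of definable sets $\varphi_i(x,a_{ij})$, with $i<\lambda$ and $j$ in an infinite set, which has two properties. For each $i$ there is an integer $n_i$ such that any $n_i$ sets of row $i$ have empty intersection; and sets chosen one from each row always have a common point in $Z$. The structure has \emph{\TP\ in $Z$} if there is such a pattern of infinite depth with $\varphi_i$ and $n_i$ independent of $i$. In a countable language it is equivalent to ask for any pattern of uncountable depth. The structure, its theory and all models of that theory are called \NTP\ if this happens for no $Z$. Valued fields are considered in the language of rings with a predicate for the valuation ring.

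Chernikov proved in \cite{Ch} that a henselian field of residue characteristic zero is \NTP\ if its residue field is. For the stronger property NIP, Anscombe and Jahnke \cite{AJ} have a classification in all characteristics. For \NTP\ in characteristic $p$, the known conditions are far apart. By a theorem of Chernikov, Kaplan and Simon (\cite{CKS}, Theorem 3.1), \emph{an infinite field of characteristic $p$ definable in an \NTP\ theory has finitely many Artin-Schreier extensions}. Kuhlmann \cite{Ku3} showed that \emph{a non trivially valued field of characteristic $p$ with finitely many Artin-Schreier extensions is dense in its perfect hull}; see also \cite{Bo}. In the other direction, \NTP\ lifts from the residue field for separably algebraically maximal Kaplansky fields, which have no Artin-Schreier extension at all (see \cite{AB}, \S 5). Anscombe and Boissonneau ask for an optimal transfer theorem and conjecture (\cite{AB}, Conjecture 5.4) that a henselian valued field of positive characteristic is \NTP\ if and only if it is tame\footnote{For imperfect fields one should read ``separably tame'', which means that the absolute ramification group is trivial. Our counterexamples are perfect, so they refute both readings.} and its residue field is \NTP.

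Let $K$ be a henselian, non trivially valued field of characteristic $p$, with residue field $k$ and value group $vK$. Our first result, theorem \ref{main}, is that \emph{$K$ is \NTP\ if and only if it satisfies the following two conditions:}
\begin{itemize}
\item[(AS)] \emph{For each $n$, the separable extensions of $K$ of degree $n$ have a bounded number of Artin-Schreier extensions.}
\item[(RG)] \emph{The valued field $K$ has \TP\ neither in $k$ nor in $vK$.}
\end{itemize}
In (RG) all the subsets of $k$ and $vK$ definable in the valued field are allowed. Example \ref{wild} shows that this is unavoidable.

Our second result, theorem \ref{bounded}, concerns the case where the Galois extensions of each given degree all become tame over a single finite extension. \emph{Such a field is \NTP\ as soon as the pure field $k$ is.} This applies to tame fields, as the conjecture predicts. But it also applies to every field with finitely many separable extensions of each degree, whatever its defect, and so \emph{the conjecture is false} (example \ref{defect}). For algebraic extensions of $\F_q((t))$ this finiteness is equivalent to \NTP. The situation is thus the same as for pseudo algebraically closed fields (\cite{CP}, \cite{Cha}) and for pseudo real and pseudo $p$-adically closed fields (\cite{Mo}).

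The idea of the proof is the following. For perfect $K$, the embeddings into $\ol K$ of a function field in one variable with prescribed initial forms are parametrized by discs, on which the Galois group acts. Extracting $p$-th roots makes the denominators in Galois averages so small that an averaged coordinate is still a coordinate, and its zero is a fixed point. Consequently the type of an element is determined by initial forms together with a cocycle with values in a pro-$p$ group, and every cocycle compatible with ramification occurs. Under (AS) these cocycles can be counted, and counting forbids the rows of an inp-pattern to be inconsistent.

The parametrization by discs rests on the uniformization of one-dimensional valued fields of Temkin \cite{Te1}; see also Kuhlmann \cite{Ku2}, and \cite{Ku1} for its use in the model theory of tame fields. Averaging with small denominators goes back to Tate \cite{Ta} and Ax \cite{Ax}. The descent of discs has been studied by Ducros \cite{Du} and Ducros and Loeser \cite{DL} in the tame case, and by Temkin \cite{Te2} over deeply ramified fields of rank one. Our embedding theorem is modelled on the one of Jarden and Kiehne \cite{JaKi} for pseudo algebraically closed fields; a different approach to fields with defect, through tame coarsenings, is due to Jahnke and Kartas \cite{JK}. The counting is akin to the measures of Chatzidakis and Ramsey \cite{CR}, and the reduction to the residue field and value group follows the general plan of \cite{Ch} and \cite{CH}.

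\section{Ramification in perfect henselian fields}\label{ram}
All fields have characteristic $p>0$. The \emph{initial form} $\ini y$ of a non zero element of a valued field $F$ is its class in $\RV(F)=F^\times/(1+\m_F)$. This group is an extension of $vF$ by the multiplicative group of the residue field. An \emph{embedding} $\RV(F)\to\RV(F')$ is a homomorphism inducing an embedding of residue fields and an embedding of ordered value groups.

We use the following classical facts (see \cite{EP}, Chapter 5). Let $\Omega$ be an algebraically closed valued field, algebraic over a subfield $F$. The group of automorphisms of the valued field $\Omega$ over $F$ maps onto the group of automorphisms of $\RV(\Omega)$ over $\RV(F)$. The kernel is the \emph{ramification group}. It is a pro-$p$ group, and it restricts onto the ramification group of every normal subextension.

\begin{lemma}\label{lift}
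With these notations, let $f$ be an embedding of the valued field $F$ in an algebraically closed valued field $\Omega'$. Every embedding $\rho\colon\RV(\Omega)\to\RV(\Omega')$ extending the one induced by $f$ is induced by an extension of $f$ to $\Omega$.
\end{lemma}
\begin{proof}
Extend $f$ to some embedding $f'$ of the valued field $\Omega$. The embedding induced by $f'$ has the same image as $\rho$. Indeed both images consist of the elements having a power in the group generated by $\RV(fF)$ and the non zero elements algebraic over the residue field of $fF$. So the two differ by an automorphism of $\RV(\Omega)$ over $\RV(F)$, and we correct $f'$ by a lift of it.
\end{proof}

\emph{Until the end of section \ref{count}, the field $K$ is perfect, henselian and non trivially valued.} We write $G=\Gal(\ol K/K)$ and $G_L=\Gal(\ol K/L)$, and denote by $\Oo$ and $\m$ the valuation ring of $\ol K$ and its maximal ideal. For a convex subgroup $H$ of $v\ol K$, let $v_H$ be the corresponding coarsening of $v$, which is henselian on $K$, and let $\m_H=\{y\in\ol K\mid v(y)>H\}$ be its maximal ideal. Its ramification group is
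$$P_H=\{\sigma\in G\mid \sigma y/y\in 1+\m_H\ \text{for all }y\in\ol K^\times\}.$$
We set $P=P_{\{0\}}$. For $H=v\ol K$ we have $\m_H=0$ and $P_H=1$.

Let $L/K$ be a finite Galois extension with group $\Delta$, and let $\Delta_H$ be the image of $P_H$ in $\Delta$. For $\sigma\in\Delta_{\{0\}}$ put
$$H_\sigma=\{\gamma\in v\ol K\mid\ |\gamma|<v(\sigma y/y-1)\ \text{for all }y\in L^\times\}.$$
Replacing $y$ by $y^{1/p}$ divides $v(\sigma y/y-1)$ by $p$. So the convex set $H_\sigma$ is stable under multiplication by $p$, and is a convex subgroup. We have $\sigma\in\Delta_H$ if and only if $H\subseteq H_\sigma$.

\begin{definition}
The \emph{jumps} of $L/K$ are the subgroups $H_\sigma$. They are finite in number, the largest is $H_1=v\ol K$, and their traces on $vL$ are definable.\footnote{In degree $p$, the proper jumps are the convex subgroups attached to independent defect by Kuhlmann and Rzepka \cite{KR}.}
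\end{definition}

\begin{lemma}\label{average}
Let $\delta>0$ be in $v\ol K$, let $H$ be the smallest jump containing $\delta$, and let $L'$ be the fixed field of $\Delta_H$. Given elements $u_\sigma\in\Oo$ for $\sigma\in\Gal(L'/K)$, with $u_1=1$, there is $\theta\in L'^\times$ such that
$$v\Big(\sum_\sigma\frac{\sigma\theta}{\theta}\,u_\sigma\Big)<\frac\delta2 .$$
\end{lemma}
\begin{proof}
Let $H'$ be the convex subgroup generated by $\delta$. Both $\Delta_{H'}$ and $\Delta_H$ consist of the $\sigma$ with $\delta\in H_\sigma$, so $L'/K$ has trivial ramification group for $v_{H'}$. This means that the characters $\theta\mapsto\sigma\theta/\theta\bmod\m_{H'}$ of $L'^\times$ are pairwise distinct. By independence of characters there are $\theta_1,\dots,\theta_n$, with $n=[L':K]$, such that the value of $\det(\sigma\theta_i/\theta_i)$ lies in $H'$. Replacing the $\theta_i$ by their $p$-th roots divides this value by $p$, so we may assume that it is $<\delta/2$. By Cramer's rule the product of this determinant with $u_1=1$ is an $\Oo$-linear combination of the sums $\sum_\sigma(\sigma\theta_i/\theta_i)u_\sigma$. One of the $\theta_i$ therefore has the required property.
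\end{proof}

\section{Galois actions on the open disc}
Let $R$ be the henselization of $\Oo[z]$ at the maximal ideal $(\m,z)$. Since $\Oo$ is henselian, for each $a\in\m$ there is an evaluation map $g\mapsto g(a)$ from $R$ to $\Oo$, with kernel $(z-a)$. In particular each $g\in R$ can be written $g(0)+g'(0)z+z^2h$ with $h\in R$. The substitutions $z\mapsto a+cz$, for $a\in\m$ and $c\in\Oo$, extend to $R$. The next lemma is a weak form of the Weierstrass preparation theorem, proved in the appendix.

\begin{lemma}\label{weier}
An element of $R$ without zeros in $\m$ is the product of a constant and a unit.
\end{lemma}

\begin{corollary}\label{newton}
Let $g\in R$ with $\alpha=v(g'(0))<\infty$, and set $B=\{a\mid v(a)>\alpha\}$. For $a,a'\in B$ we have $v(g(a)-g(a'))=\alpha+v(a-a')$. If $v(g(0))>2\alpha$, then $g$ has exactly one zero in $B$.
\end{corollary}
\begin{proof}
With $h$ as above, $a^2h(a)-a'^2h(a')$ has value $>\alpha+v(a-a')$, which gives the first assertion. For $c=g'(0)$, the element $c^{-2}g(cz)$ of $R$ has constant term in $\m$ and linear coefficient $1$. It is not the product of a constant and a unit, so it has a zero in $\m$.
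\end{proof}

\begin{proposition}\label{fixed}
Let $L/K$ be a finite Galois extension, let $(\sigma,a)\mapsto\sigma*a$ be an action of $G$ on the set $\m$, and assume the following:
\begin{enumerate}
\item $\tau*a=\tau(a)$ for $\tau\in G_L$.
\item For each $\sigma\in G$ there is $g_\sigma\in R$, with $g_\sigma'(0)$ a unit, such that $\sigma(\sigma^{-1}*a)=g_\sigma(a)$ for all $a\in\m$.
\item $\sigma*a-a\in\m_H$ for all $a\in\m$ and $\sigma\in P_H$, whenever $H$ is a jump of $L/K$ containing $\min_{\tau\in G}v(\tau*0)$.
\end{enumerate}
Then the action has a fixed point.
\end{proposition}
\begin{proof}
By (2) and corollary \ref{newton}, the action is by isometries. For $a\in\m\cap L$ set $\delta(a)=\min_\tau v(\tau*a-a)$. Suppose that $\delta(0)\leq\delta(a_0)<\infty$, and let $H$ be the smallest jump containing $\delta(a_0)$. We shall find $a_1\in\m\cap L$ with $\delta(a_1)>H$. As there are finitely many jumps and the last is $v\ol K$, repeating this from $a_0=0$ leads to a point with $\delta=\infty$, that is, to a fixed point.

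After conjugating the action by a translation we may take $a_0=0$; condition (3) holds for $H$. From the definition of $g_\sigma$ we get
\begin{equation}\label{equiv}
g_\sigma(\tau*a)=\tau\big(g_{\tau^{-1}\sigma}(a)\big).
\end{equation}
By (1), the function $g_\sigma$ depends only on the image of $\sigma$ in $\Delta=\Gal(L/K)$. By (3), and because $P_H$ acts trivially on $\Oo/\m_H$, its values modulo $\m_H$ depend only on the image of $\sigma$ in $\Delta/\Delta_H$.

Choose representatives $\Sigma\subset G$ for $\Delta/\Delta_H$, with $1\in\Sigma$ and $g_1=z$. Apply lemma \ref{average} to $\delta(a_0)$ and $u_\sigma=g'_\sigma(0)$, and put
$$T=\sum_{\sigma\in\Sigma}\frac{\sigma\theta}{\theta}\,g_\sigma\in R,\qquad\alpha=v(T'(0)).$$
We have $v(T(0))\geq\delta(a_0)>2\alpha$, so $T$ has a unique zero $a_1$ in $B=\{v>\alpha\}$. The function $T$ commutes with $G_L$, hence $a_1\in L$. Since $\delta(a_0)>\alpha$, the disc $B$ is stable under the action.

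For $\tau\in G$, the set $\tau^{-1}\Sigma$ is another system of representatives, and $\theta$ is fixed by $\Delta_H$. So \eqref{equiv} gives
$$T(\tau*a_1)\equiv\frac{\tau\theta}{\theta}\,\tau\big(T(a_1)\big)=0\pmod{\m_H}.$$
By corollary \ref{newton} we obtain $\alpha+v(\tau*a_1-a_1)>H$. As $\alpha\in H$, this says that $\delta(a_1)>H$.
\end{proof}

\section{The equivariant embedding theorem}\label{emb}
From now on we also take $K$ to be a special model whose cardinal has cofinality $\kappa>2^{\aleph_0}$ (see \cite{Ho}, 10.4). Then $K$, and each structure interpreted in it, is $\kappa$-saturated and strongly $\kappa$-homogeneous. This applies in particular to finite extensions of $K$. \emph{Small} means of cardinality $<\kappa$.

\subsection{Marked fields and their points}
\begin{definition}
A \emph{marked field} is a small valued field $F$, with an action of $G$ which preserves values and has open stabilizers, and with an equivariant embedding $\rho\colon\RV(F)\to\RV(\ol K)$. We identify $vF$ with its image in $v\ol K$ and require that for every convex subgroup $H$,
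\begin{equation}\label{mark}
v(\sigma y/y-1)>H\qquad\text{for }\sigma\in P_H,\ y\in F^\times .
\end{equation}
A \emph{point} of $F$ is a field embedding $f\colon F\to\ol K$ such that $\ini f(y)=\rho(\ini y)$ for all $y\neq0$.
\end{definition}
Points preserve values. The group $G$ acts on them by $\sigma\cdot f=\sigma\circ f\circ\sigma^{-1}$, and the fixed points are the equivariant ones. Every small $G$-stable subfield of $\ol K$ is marked by the inclusion.

\begin{lemma}\label{compact}
Let the marked field $F$ be a directed union of $G$-stable subfields $F_i$ containing a subfield $C$. If a given point of $C$ extends to an equivariant point $f_i$ of each $F_i$, it extends to an equivariant point $f$ of $F$. If moreover an element $b\in\bigcap F_i$ is sent by all the $f_i$ into a definable set $X\subset K$, we may require $f(b)\in X$.
\end{lemma}
\begin{proof}
An equivariant point sends $y\in F$ into the finite extension of $K$ fixed by the stabilizer of $y$. Take one variable for each $y$, ranging over this extension. The requirements on $f$ form a small set of first order conditions on these variables. Each finite subset is satisfied by some $f_i$, and we conclude by saturation.
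\end{proof}

\subsection{Statement and proof}
We use the following case of a theorem of Temkin (\cite{Te1}, Theorem 2.1.8). \emph{If $F/C$ is a finitely generated extension of valued fields of transcendence degree one and $C$ is algebraically closed, there is $x\in F$ such that $F/C(x)$ is finite and unramified.} This means that the valuation ring of $F$ is a localization of an \'etale algebra over that of $C(x)$. In particular $F/C(x)$ is separable and $vF=vC(x)$.

\begin{theorem}\label{embedding}
Let $F$ be a marked field, of transcendence degree at most one over a $G$-stable algebraically closed subfield $C$. Every equivariant point of $C$ extends to an equivariant point of $F$.
\end{theorem}
\begin{proof}
We identify $C$ with its image in $\ol K$. By lemma \ref{compact} we may assume that $F\neq C$ is finitely generated over $C$. Choose $x$ as in Temkin's theorem, and let $\mathcal D$ be the set of points of $F$ which are the identity on $C$.

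\smallskip\noindent\emph{The set of points.} Since $C$ is algebraically closed, the points of $C(x)$ over $C$ correspond to the elements of
$$X=\{x'\in\ol K\setminus C\mid \ini(x'-c)=\rho(\ini(x-c))\ \text{for all }c\in C\}.$$
As $\Oo$ is henselian, each of them has a unique extension to the valued field $F$ inducing $\rho$ on the residue field. This extension is a point because $vF=vC(x)$. So $f\mapsto f(x)$ is a bijection $\mathcal D\to X$. The same reasoning applies to $\sigma x$ for $\sigma\in G$, so $f\mapsto f(\sigma x)$ is injective on $\mathcal D$. Let $L/K$ be a finite Galois extension such that $G_L$ fixes $x$. Then $G_L$ acts on $\mathcal D$ by its usual action on $X$. Set $\gamma_c=v(x-c)$ for $c\in C$. There are two cases.

(a) The $\gamma_c$ have a maximum. After translating $x$ we may assume that it is $\gamma_0$. Then $\ini(x-c)$ is determined by $\ini x$ and $\ini c$, so that $X=x_0+x_0\m$ for any $x_0$ with $\ini x_0=\rho(\ini x)$. We enlarge $L$ so that $x_0\in L$.

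(b) The $\gamma_c$ have no maximum. For each $c$ choose $c'$ with $\gamma_{c'}>\gamma_c$. Then $X$ is the intersection of the nested discs $B_c=c'+(c'-c)\m$. We claim that again $X$ contains an element $x_0\in L$. For $\sigma\in G_L$ we have $\sigma c'-c'=(x-c')-\sigma(x-c')$. This has value $\geq\gamma_{c'}$, and by \eqref{mark} it has value $>\gamma_{c'}+H$ if $\sigma\in P_H$. So $B_c$ is stable under $G_L$, and $v(\sigma y-y)>\gamma_c+H$ for $y\in B_c$ and $\sigma\in P_H\cap G_L$. Proposition \ref{fixed}, over the base field $L$ and with affine functions $g_\sigma$, shows that $B_c$ meets $L$. The claim follows by saturation.

\smallskip\noindent\emph{Choice of a disc.} Let $f_0\in\mathcal D$ correspond to $x_0$. Its orbit is finite, and we may assume that it is not fixed. The minimum $\delta_0$ of the values $v((\sigma\cdot f_0)(x)-x_0)$ lies in $vL$ and exceeds all the $\gamma_c$. We choose $r\in L$ such that, with $\delta=\delta_0-v(r)$:
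\begin{itemize}
\item $\delta>0$, and $v(r)\geq\gamma_c$ for all $c$;
\item for each jump $H$ of $L/K$ containing $\delta$, there is $c$ with $v(r)-\gamma_c\in H$.
\end{itemize}
In case (a), take $r=x_0$. In case (b), let $S=\{\delta_0-\gamma_c\mid c\in C\}$. It suffices to find a positive $\delta\in vL$ which is smaller than all elements of $S$ and lies in none of the jumps disjoint from $S$. For $s\in S$ with $ns\in vL$ and $p^e>n$, the element $ns/p^e$ of $vL$ is smaller than $s$ and lies in none of these jumps. The jumps being definable, $\delta$ exists by saturation.

The disc $x_0+r\m$ is contained in $X$. For $a\in\m$, let $f_a$ be the point with $f_a(x)=x_0+ra$. These points include the orbit of $f_0$.

\smallskip\noindent\emph{The action on the disc.} The substitution $x\mapsto x_0+rz$ sends $x-c$ to the product of $x_0-c$ and an element of $1+z\Oo$. So it defines a local homomorphism from the valuation ring of $C(x)$ to $R$. Since $R$ is henselian, this extends to the valuation ring of $F$, inducing $\rho$ on residue fields, and then to a homomorphism $j\colon F\to R\otimes_\Oo\ol K$. By uniqueness, $j(y)(a)=f_a(y)$. Set
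$$g_\sigma=\frac{j(\sigma x)-\sigma x_0}{\sigma r},\qquad\text{so that}\qquad(\sigma^{-1}\cdot f_a)(x)=x_0+r\,\sigma^{-1}(g_\sigma(a)).$$
The function $g_\sigma$ is injective on $\m$. The $C$-derivation $y\mapsto j(y)'(0)$ of $F$ is not zero and $F/C(\sigma x)$ is separable, so $u_\sigma=g'_\sigma(0)$ is not zero. Thus $(g_\sigma-g_\sigma(0))/z$ has no zero in $\m$, and by lemma \ref{weier} it is the product of $u_\sigma$ and a unit of $R$. By corollary \ref{newton},
$$v(g_\sigma(a)-g_\sigma(a'))=v(u_\sigma)+v(a-a').$$
Now $\sigma^{-1}$ permutes the orbit of $f_0$, which is finite with at least two elements. Hence $v(u_\sigma)=0$ and $g_\sigma(0)\in\m$. It follows that $g_\sigma\in R$, and that $\sigma\cdot f_a=f_{\sigma*a}$ for an action of $G$ on $\m$ satisfying (1) and (2) of proposition \ref{fixed}, with $\min_\tau v(\tau*0)=\delta$.

Let $H$ be a jump containing $\delta$, let $\sigma\in P_H$, and take $c$ with $v(r)-\gamma_c\in H$. By \eqref{mark} and the definition of $P_H$, the quotient of $(\sigma\cdot f_a)(x-c)$ by $f_a(x-c)$ lies in $1+\m_H$. So $v(r)+v(\sigma*a-a)>\gamma_c+H$, which is condition (3). Proposition \ref{fixed} now gives a fixed point.
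\end{proof}

\subsection{Elementary maps}
Let us call \emph{symmetry} a pair $(\rho,\iota)$ consisting of an automorphism of $\RV(\ol K)$ and a continuous automorphism of $G$, such that $\rho\circ\sigma=\iota(\sigma)\circ\rho$ for all $\sigma$ and $\iota(P_H)=P_{\rho(H)}$ for all $H$.

\begin{proposition}\label{elem}
Let $(\rho,\iota)$ be a symmetry, $A\subset K$ a small subfield, and $f\colon\ol A\to\ol K$ a field embedding with $\ini\circ f=\rho\circ\ini$ and $f\circ\sigma=\iota(\sigma)\circ f$ for all $\sigma$. Then the map which is $f$ on $A$ and $\rho$ on $k$ and $vK$ is an elementary map of $K$.
\end{proposition}
\begin{proof}
Since $K$ is perfect, $f$ sends $\ol A\cap K$ into $K$. Given $b\in K$, let $G$ act on $\ol{A(b)}$ through $\iota^{-1}$. This field is marked by $\rho$, so theorem \ref{embedding} extends $f$ to it with the same properties. The same holds for $f^{-1}$ and the inverse symmetry. Thus these maps form a back-and-forth system. Extending $f$ to representatives of given elements of $k$ and $vK$ gives the statement.
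\end{proof}

\section{Counting cocycles}\label{count}
For a small subfield $M\subset K$ and $b\in K\setminus\ol M$, set
$$U(b/M)=\{b'\in K\mid v(b'-b)>v(b-m)\ \text{for all }m\in\ol M\}.$$
It is the set of those $b'$ for which $\ini(b'-m)=\ini(b-m)$ for all $m\in\ol M$.

\begin{proposition}\label{helly}
Assume that $K$ satisfies {\rm (AS)}. Let $(X_j)$ be an uncountable family of $M$-definable subsets of $K$, each of which meets $U(b/M)$. Then for every $n$ there are $n$ distinct indices $j$ for which the $X_j$ have a common point.
\end{proposition}
\begin{proof}
Put $C=\ol M$ and $\Omega=\ol{M(b)}$, marked by the inclusion. Let $\Pi$ be the ramification group of $\Omega/C(b)$, and $\Pi_H\subseteq\Pi$ the subgroup of those $\pi$ with $\pi y/y\in1+\m_H$ for all $y\in\Omega^\times$. These pro-$p$ groups are normalized by the image of $G$ in $\operatorname{Aut}(\Omega/M(b))$. The letter $N$ will denote open normal $G$-stable subgroups of $\Pi$. Let $W_N$ be the set of continuous cocycles $c\colon G\to\Pi/N$ such that $c(P_H)\subseteq\Pi_HN/N$ for all $H$.

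\smallskip\noindent\emph{The set $W_N$ is finite.} Let $G'$ be an open subgroup acting trivially on $\Pi/N$. A cocycle is determined by its restriction to $G'$, which is a homomorphism, and by its values on coset representatives. By (AS) the maximal pro-$p$ quotient of $G'$ is finitely generated, whence the claim.

\smallskip\noindent\emph{Every element of $W_N$ comes from a point.} Say that a point $f$ of $\Omega$ is \emph{rational} if it is the identity on $C$ and $f(b)\in K$. Its image $\ol{M(f(b))}$ is then $G$-stable, and
$$c_f(\sigma)=f^{-1}\circ\sigma\circ f\circ\sigma^{-1}$$
is a continuous cocycle with values in $\Pi$ which sends $P_H$ into $\Pi_H$. So it defines an element of each $W_N$.

Conversely let $c\in W_N$. Choose a finite extension $F$ of $C(b)$, stable under $\Pi$ and $G$, such that $N$ is the kernel of the action of $\Pi$ on $F$. Letting $\sigma$ act by $c(\sigma)\circ\sigma$ gives a new action of $G$ on $F$, which is unchanged on $C(b)$ and on $\RV(F)$. The condition on $c(P_H)$ ensures \eqref{mark}. By theorem \ref{embedding}, there is a point of $F$ over $C$ which is equivariant for the new action. It sends $b$ into $K$, and by lemma \ref{lift} it extends to a rational point $f$ of $\Omega$. Equivariance on $F$ says that $c_f\equiv c\bmod N$.

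\smallskip\noindent\emph{For $N'\subseteq N$, the fibers of $W_{N'}\to W_N$ all have the same cardinality.} They are not empty, by the previous step. Since $\Pi/N'$ is a $p$-group, taking successive commutators of $N$ with $\Pi$ reduces us to the case where $V=N/N'$ is central in $\Pi/N'$. Each fiber is then a principal homogeneous space under one and the same group, that of the cocycles $G\to V$ sending each $P_H$ into $V\cap(\Pi_HN'/N')$.

\smallskip\noindent\emph{If $f$ is rational and $f(b)$ lies in an $M$-definable set $X$, there is $N$ such that $f'(b)\in X$ for every rational $f'$ with $c_{f'}\equiv c_f\bmod N$.} Suppose not. Let $\sigma$ act on $\Omega$ by $c_f(\sigma)\circ\sigma$. For this action, each finite extension of $C(b)$ stable under $\Pi$ and $G$ has an equivariant point over $C$ sending $b$ into $K\setminus X$. By lemma \ref{compact}, the field $\Omega$ has such a point $f'$. Then $f'\circ f^{-1}$ satisfies the hypotheses of proposition \ref{elem} for the identity symmetry. So $f(b)$ and $f'(b)$ have the same type over $M$, a contradiction.

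\smallskip
We can now conclude. By lemma \ref{lift}, each element of $U(b/M)$ is the image of $b$ by a rational point. So for each $j$ we have a rational point $f_j$ with $f_j(b)\in X_j$, and a subgroup $N_j$ given by the last step. Infinitely many $W_{N_j}$ have the same cardinality $w$. Take $wn$ of these indices, and let $N$ be the intersection of the corresponding $N_j$. For each of them, the elements of $W_N$ which reduce to $c_{f_j}$ modulo $N_j$ make up a proportion $1/w$ of $W_N$. Hence some element of $W_N$ has this property for $n$ indices. It comes from a rational point $f$, and $f(b)$ lies in the $n$ corresponding sets.
\end{proof}

\section{Henselian fields without the tree property of the second kind}
\begin{theorem}\label{main}
A henselian, non trivially valued field of characteristic $p$ is \NTP\ if and only if it satisfies {\rm (AS)} and {\rm (RG)}.
\end{theorem}
The three properties depend only on the theory, so we work in a special model. The necessity of (RG) is clear. That of (AS) follows, by saturation, from the theorem of \cite{CKS} quoted in the introduction, applied to the finite extensions of $K$.

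For the converse we use two results of Chernikov (\cite{Ch}, \S\S 2 and 3). First, a theory with \TP\ has \TP\ in a single variable. Second, if there is an inp-pattern of depth $\lambda_1\times\lambda_2$ in $\operatorname{tp}(b_1b_2/A)$, there is one of depth $\lambda_1$ in $\operatorname{tp}(b_1/A)$ or one of depth $\lambda_2$ in $\operatorname{tp}(b_2/Ab_1)$.

\subsection{The perfect case}\label{perfect}
Suppose that $K$ is perfect, satisfies (AS) and (RG), and has \TP. There is then a pattern of subsets $X_{ij}=\varphi(K,a_{ij})$ of $K$, with $i<\omega_1$ and $j\in\R$, whose rows are mutually indiscernible in a Skolemization of the theory. Let $M_i\prec K$ be the Skolem hull of row $i$. Translating the indices of row $i$ by $j$ gives an automorphism $\tau_{ij}$ of the valued field $K$ which stabilizes $M_i$ and fixes the other $M_{i'}$ pointwise. As $K/M_{i'}$ is regular, for any given $i'\neq i$ we can extend $\tau_{ij}$ to $\ol K$ so that it fixes $\ol{M_{i'}}$ pointwise.

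Take $b\in\bigcap_iX_{i0}$, so that $\tau_{ij}b\in X_{ij}$. The element $b$ lies in no $M_i$, since otherwise it would belong to all the sets of another row. So it is transcendental over each $M_i$. By proposition \ref{helly} we have:
\begin{itemize}
\item[$(*)$] \emph{If $M\supseteq M_i$ is small, no set $U(b'/M)$ meets all the sets of row $i$.}
\end{itemize}
Put $D_i=\{v(b-m)\mid m\in\ol{M_i}\}$. We distinguish three cases.

\smallskip\noindent\emph{For some $i\neq i'$ there is $m'\in\ol{M_{i'}}$ with $v(b-m')>D_i$.} Then for all $m\in\ol{M_i}$ we have $v(b-m')>v(m-m')=v(b-m)$. Applying $\tau_{ij}$, which fixes $m'$ and permutes $\ol{M_i}$, we get $v(\tau_{ij}b-m')>v(m-m')$ for all $m\in\ol{M_i}$. Hence $\tau_{ij}b\in U(b/M_i)$ for all $j$, contradicting $(*)$.

Outside of this case the sets $D_i$ are mutually cofinal, and all the $U(b/M_i)$ are equal to one set $U$.

\smallskip\noindent\emph{The $D_i$ have no maximum.} Given $m\in\ol{M_0}$, choose $m'\in\ol{M_0}$ with $v(b-m')>v(b-m)=v(m-m')$. Then $v(\tau_{1j}b-m')>v(m-m')$ as well. So $\tau_{1j}b\in U$ for all $j$, contradicting $(*)$ for row $1$.

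\smallskip\noindent\emph{The $D_i$ have a maximum.} Write it $v(b-m_0)$ with $m_0\in\ol{M_0}$. Let $Y$ be the quotient of $K\setminus\{m_0\}$ by the equivalence relation $v(y-y')>v(y-m_0)$, and let $\beta\in Y$ be the class of $b$, which is $U$. If $\mu$ is the minimal polynomial of $m_0$ over $M_0$, we have $v(\mu(y))=\deg\mu\cdot v(y-m_0)$ for $y\in K$. So $Y$ is interpretable over $M_0$, and $v\circ\mu$ defines a map $Y\to vK$. If a fiber of this map contains two classes, represented by $y_0$ and $y_1$, then the residue of $(y-y_0)/(y_1-y_0)$ embeds this fiber definably in $k$. By (RG) and Chernikov's second result, there is no inp-pattern of depth $\omega_1$ in $\operatorname{tp}(\beta/M_0)$. We shall construct one.

Let $i\geq1$, let $Y_{ij}$ be the image of $X_{ij}\setminus\{m_0\}$ in $Y$, and set $Z_i=\bigcap_jY_{ij}$. By $(*)$ we have $\beta\notin Z_i$. Suppose that all finite intersections of sets $Y_{ij}$ of this row are infinite, and let $M=M_0M_i$. For each $m\in\ol M$, the elements $y$ with $v(y-m)>v(y-m_0)$ lie in a single class. By saturation, $Z_i$ contains a class different from all of these. If $b'$ represents it, this class is $U(b'/M)$, which contradicts $(*)$.

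So some finite intersection is finite. Therefore $Z_i$ is finite, and is the intersection of a finite number $n_i$ of the $Y_{ij}$. By indiscernibility any $n_i$ of them have an intersection of the same cardinality, which must be $Z_i$. The sets $Y_{ij}\setminus Z_i$ thus have $n_i$-inconsistent rows. They contain $\beta$ when $j=0$. Applying products of the $\tau_{ij}$, which fix $M_0$ and preserve all the $Z_i$, shows that every path is consistent with $\operatorname{tp}(\beta/M_0)$. This is the desired pattern, and the contradiction proves the theorem for perfect fields.\qed

\subsection{Passage from the perfect hull}
Consider now an imperfect field $K_0$ satisfying (AS) and (RG). By Kuhlmann's theorem it is dense in its perfect hull. Let $(K',K)$ be a special model, as in section \ref{emb}, of the theory of the pair $(K_0^{1/p^\infty},K_0)$. The following properties are expressed by first order sentences and so hold in this model: $K'$ is perfect and henselian, $K$ is dense in $K'$, and restriction identifies their absolute Galois groups. In particular an element of $K'$ which is separable algebraic over $K$ lies in $K$, and $K^{\rm sep}$ is dense in $\ol{K'}$. We apply the previous sections to $K'$, which satisfies (AS).

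\begin{lemma}\label{perturb}
Let $A\subset K'$ be a small subfield, $s$ a finite tuple of $K'$ algebraically independent over $A$, and $E=\ol{A(s)}$. If the tuple $s'$ of $K'$ satisfies $v(s'-s)>vE$, there is an equivariant point $f$ of $E$ over $\ol A$ with $f(s)=s'$ and $v(f(y)-y)>vE$ for all $y\in E$.
\end{lemma}
\begin{proof}
Let $H$ be the convex hull of $vE$. The residue map of $v_H$ is equivariant and is injective on $E$. Since $s$ and $s'$ have the same residues, it maps $\ol{A(s')}$ isomorphically onto the image of $E$. Compose the two isomorphisms.
\end{proof}
By proposition \ref{elem} such a point is elementary for $K'$, together with the identity of $k$ and $vK$. By saturation and density, $s'$ can be chosen in $K$.

\begin{lemma}\label{hull}
The field $K'$ is \NTP.
\end{lemma}
\begin{proof}
Let $Z$ be a subset of $k$ or $vK$ definable in $K'$. Its parameters generate a field $\F_p(s,y)$, with $s$ algebraically independent and $y$ separable over $\F_p(s)$. Moving $s$ into $K$ by lemma \ref{perturb} also moves $y$ into $K$ and does not change $Z$. So we may assume that the parameters form a tuple $a$ of $K$.

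An automorphism of the valued field $K$ extends to $\ol K$, and by density of $K^{\rm sep}$ it defines a symmetry for $K'$. If it fixes $a$, it preserves $Z$ by proposition \ref{elem}. Being definable in the pair and invariant under these automorphisms, $Z$ is definable in $K$, by compactness.

Now a pattern witnessing \TP\ for $K'$ in $k$ or $vK$ can be chosen so that all its parameters have the same type in the pair. Its sets are then instances of one formula of $K$, contrary to (RG). So $K'$ satisfies (RG), and subsection \ref{perfect} applies.
\end{proof}

If $[K:K^p]$ is finite, we add constants for a $p$-basis to the language, consider only subfields containing it, and call every tuple \emph{free}. If $[K:K^p]$ is infinite, we call a tuple of $K$ \emph{free over $A$} if it is $p$-independent over $AK^p$. In both cases, tuples free over a given small field are dense. Call a small subfield $A$ \emph{good} if $K/A$ is separable.

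Let $A\subseteq B$ be good, and let $e$ be a $p$-basis of $B$ over $A$; it is empty if $[K:K^p]$ is finite. An embedding $B\to K$ sending $A$ onto a good field $A_1$ has good image if and only if the image of $e$ is free over $A_1$. Moreover, each finite subset of $B$ lies in a subfield $A(s,y)$, where $s$ is algebraically independent over $A$ and contains any prescribed finite part of $e$, and $y$ is separable algebraic over $A(s)$.

\begin{lemma}\label{good}
An isomorphism $f\colon A\to A_1$ between good subfields which is elementary for $K'$ is elementary for $K$.
\end{lemma}
\begin{proof}
We show that these isomorphisms form a back-and-forth system. Let $B\supseteq A$ be good. We need an extension $B\to K$ of $f$ which is elementary for $K'$ and makes $e$ free over $A_1$. By saturation of the pair, it suffices to treat a subfield $A(s,y)$ as above and to make $s$ free. Extend $f$ to an elementary map $A(s,y)\to K'$, and use lemma \ref{perturb} to move the image of $s$ to a tuple of $K$ free over $A_1$. The image of $y$ then lies in $K$.
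\end{proof}

\begin{proof}[End of the proof of theorem \ref{main}]
Suppose that $K$ has \TP. Take a pattern $\varphi(x,a_{ij})$ of depth $\omega_1$, with $n$-inconsistent rows which are mutually indiscernible in a Skolemization of the pair, and let $b$ realize the column $j=0$. Let $N\prec K$ be the trace on $K$ of the Skolem hull of the array. Choose a countable elementary substructure $(B,A)$ of the pair of fields $(K,N)$ with $b\in B$. Then $A$ and $B$ are good, $B$ and $N$ are algebraically independent over $A$, and a $p$-basis $e$ of $B$ over $A$ is free over $N$. After discarding countably many rows, the rows are mutually indiscernible over $A$. Let $M_{ij}\subset N$ be the trace on $K$ of the Skolem hull of $Aa_{ij}$.

The field $BM_{i0}$ is good. By lemma \ref{good}, the formula $\varphi(b,a_{i0})$ follows from the type of $B$ over $M_{i0}$ in $K'$, the inclusion $B\subset K$, and the freeness of $e$ over $M_{i0}$. By compactness, there are a subfield $A(s,y)$ as above, a rational expression $b=q(s,y)$ over $A$, and a set $\Psi_i\ni(s,y)$ definable in $K'$ over $M_{i0}$, with the following property: if $(s',y')\in\Psi_i$ has coordinates in $K$ and $s'$ is free over $M_{i0}$, then $\varphi(q(s',y'),a_{i0})$ holds. As $B$ is countable, we may assume that $s$, $y$ and $q$ are independent of $i$.

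Let $\Phi\in A[S,Y]$ be an irreducible equation for $(s,y)$, and let $V$ be the set of $K'$-points where $\Phi=0$ and $\partial\Phi/\partial Y\neq0$. By lemma \ref{perturb} over $M_{i0}$, the point $(s,y)$ lies in the interior $O_{i0}$ of $\Psi_i\cap V$ in $V$. Let $O_{ij}$ be the corresponding set over $M_{ij}$. By mutual indiscernibility every path of the array $(O_{ij})$ is consistent. So by lemma \ref{hull}, some $n$ sets of one row have a non empty intersection. It is open in $V$, and its projection to the space of the $S$ is open because $K'$ is henselian. Hence it contains a point $(s',y')$ where $s'$ is a tuple of $K$ free over $N$. Then $y'\in K$, and $q(s',y')$ satisfies $n$ formulas of one row of the original pattern, a contradiction.
\end{proof}

\section{Fields with bounded wild ramification}
\begin{definition}
A field is \emph{bounded} if it has finitely many separable extensions of each degree. A henselian field $K$ has \emph{bounded wild ramification} if for each $n$ there is a finite Galois extension $L_n/K$ such that $LL_n/L_n$ has trivial ramification group for every Galois extension $L/K$ of degree at most $n$.
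\end{definition}
Bounded henselian fields and separably tame fields have bounded wild ramification. Once the degrees of the $L_n$ are fixed the condition is first order, so it depends only on the theory of $K$.

\begin{theorem}\label{bounded}
A henselian, non trivially valued field $K$ of characteristic $p$ with bounded wild ramification is \NTP\ if and only if its residue field is \NTP\ as a pure field.
\end{theorem}
\begin{proof}
The condition is clearly necessary. Assume that $k$ is \NTP\ and that $K$ is special. If $L/K$ is finite and separable, all the Artin-Schreier extensions of $L$ become tame, hence unramified, over a single finite extension $L'$. The residue field of $L'$ has finitely many Artin-Schreier extensions, by \cite{CKS} or because it is finite. So $L$ has finitely many, and (AS) follows by saturation. In particular $K$ is dense in its perfect hull, which therefore has the same residue field, and which has bounded wild ramification. The last proof of the previous section shows that $K$ is \NTP\ if its perfect hull is. So we may assume that $K$ is perfect and special, and it remains to prove (RG).

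Fix a countable $M_0\prec K$. Let $\Gamma$ be the ordered group $vK$ with predicates for the jumps of the extensions $LK/K$, where $L/M_0$ is finite Galois. Ordered abelian groups are NIP (\cite{GS}), convex subgroups are externally definable, and naming externally definable sets preserves NIP (\cite{Sh}). So $\Gamma$ is NIP, and hence \NTP. A pattern witnessing \TP\ can be chosen with all its parameters of the same type over $M_0$. So it suffices to show that the subsets of $k$ and $vK$ definable in $K$ are definable in the pure field $k$ and in $\Gamma$ respectively.

Let $M\prec K$ be small and $\aleph_1$-saturated and contain $M_0$. By compactness, we need only show that any automorphism $\rho_1$ of $k$ over the residue field of $M$, and any automorphism $\rho_2$ of $\Gamma$ over $vM$, preserve the $M$-definable sets.

Recall that $\aleph_1$-saturated abelian groups are pure-injective (\cite{Ho}, 10.7). As $vM$ and $vK/vM$ are torsion free, there is a splitting $\RV(K)=k^\times\times vK$ which restricts to a splitting of $\RV(M)$. So $(\rho_1,\rho_2)$ defines an automorphism of $\RV(K)$ over $\RV(M)$. Extend it first to $\ol k$ and then, by divisibility, to an automorphism $\rho$ of $\RV(\ol K)$. Since $G$ maps onto $G_M=\Gal(\ol M/M)$, we can arrange that $\rho$ is the identity on $\RV(\ol M)$.

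Let $P_M\subset G_M$ be the ramification group. The map $P\to P_M$ is surjective because $M\prec K$. It is injective because the fields $L_n$ can be defined over $M$, and even over $M_0$. Therefore
$$G=G_M\times_{G_M/P_M}G/P .$$
Now $G/P$ is the group of automorphisms of $\RV(\ol K)$ over $\RV(K)$. Conjugation by $\rho$ on this factor, and the identity on $G_M$, define an automorphism $\iota$ of $G$ with $\rho\circ\sigma=\iota(\sigma)\circ\rho$, which is the identity on $P$. Since $P$ acts faithfully on $\ol{M_0}$, its closed subgroup $P_H$ is determined by the position of $H$ with respect to the jumps named in $\Gamma$. Hence $P_{\rho(H)}=P_H$, and $(\rho,\iota)$ is a symmetry. Proposition \ref{elem}, applied to the identity of $\ol M$, ends the proof.
\end{proof}

\begin{corollary}\label{small}
Let $K$ be a henselian, non trivially valued field of characteristic $p$ with finitely many tamely ramified extensions of each degree. Then $K$ is \NTP\ if and only if it is bounded and its residue field is \NTP. In particular, an algebraic extension of $\F_q((t))$ is \NTP\ if and only if it is bounded.
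\end{corollary}
\begin{proof}
Sufficiency is theorem \ref{bounded}. A Galois extension of degree $n$ is a Galois $p$-extension of one of finitely many tame extensions, so (AS) implies that $K$ is bounded. For an algebraic extension of $\F_q((t))$ the tame Galois group is metacyclic. The residue field is finite, or is a bounded pseudo algebraically closed field, and then it is simple (\cite{CP}) and so \NTP.
\end{proof}

\section{Two examples with defect}
\begin{example}\label{defect}
\emph{\NTP\ fields which are not defectless.} Let $E$ be the perfect hull of $\F_p((t))$ and let $y$ be a root of $y^p-y=t^{-1}$. This equation defines a wildly ramified extension of $\F_p((t))$, so $y$ is moved by an element $\sigma_0$ of the ramification group of $E$. Let $\sigma_1,\sigma_2$ lift two topological generators of the tame Galois group of $E$. Denote by $K_1\subset\ol E$ the fixed field of $\sigma_0$, and by $K_2$ that of $\sigma_0,\sigma_1,\sigma_2$.\footnote{Fixed fields of this kind were used by Fehm to obtain fields with a single Artin-Schreier extension; see \cite{CKS}, \S 5.2.}

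Both fields are perfect and henselian. They are bounded, since their absolute Galois groups are finitely generated. The field $K_1$ contains the maximal tame extension of $E$, so its residue field is $\ol{\F}_p$ and its value group is $\Q$. The field $K_2$ is linearly disjoint from that extension, so its residue field is $\F_p$ and its value group is $\Z[1/p]$. By theorem \ref{bounded}, both are \NTP.

On the other hand $K_i(y)/K_i$ has degree $p$ and its Galois group is its ramification group. The residue field being perfect and the value group $p$-divisible, this extension is immediate, with defect $p$. So $K_1$ and $K_2$ are counterexamples to Conjecture 5.4 of \cite{AB}. Their completions have the same Galois groups, residue fields and value groups, and are perfectoid counterexamples. The field $K_2$ also shows that the residue field of an \NTP\ henselian field of positive characteristic may be finite, which was asked by Hrushovski (see \cite{CKS}, \S 5.2).
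\end{example}

\begin{example}\label{wild}
\emph{A field with residue field $\ol{\F}_p$ which satisfies {\rm (AS)} and has \TP.} Let $\ell\neq p$ be a prime and let $\Gamma\subset\R$ be a free $\Z_{(\ell)}$-module of countably infinite rank. The henselization $E$ of $\ol{\F}_p(t^\Gamma)$ is perfect. Its tame Galois group $T$ is an abelian pro-$\ell$ group, so its absolute Galois group is a semidirect product $P\rtimes T$. A line $s$ of the $\F_\ell$-vector space $\Gamma/\ell\Gamma$, generated by some $\gamma>0$, defines an extension $E_s=E(t^{\gamma/\ell})$ and a subgroup $T_s\subset T$ of index $\ell$.

For $c\in\ol{\F}_p^\times$, the equation $y^p-y=ct^{-\gamma/\ell}$ has no root in the completion of $E_s$, because the exponents of its Hahn series solutions accumulate at $0$. Letting $c$ range over $\F_p(\mu_\ell)$ gives a quotient $V_s$ of $P$ which is a non trivial irreducible $\F_p[T/T_s]$-module. As the orders are coprime, the centralizer of $T_s$ in $P$ maps onto $V_s$. Let $P_s$ be a minimal closed $T$-stable subgroup of this centralizer which maps onto $V_s$. By minimality, $P_s$ is generated by the $\ell$ conjugates of one element, and $[P_s,T]=P_s$. It follows that
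\begin{equation}\label{comm}
[P_s,T']=P_s\quad\text{for every closed subgroup }T'\subseteq T\text{ not contained in }T_s .
\end{equation}
Given a set $\mathcal S$ of lines, let $G$ be the closed subgroup generated by $T$ and the $P_s$ for $s\in\mathcal S$. Its fixed field $K$ has residue field $\ol{\F}_p$ and value group $\Gamma$.

Let $G'\subset G$ be open of index $n$. Let $T'$ be the intersection of $T$ with all the conjugates of $G'$, and let $Z\subset G'$ be the closed normal subgroup of $G$ generated by $T'$. Every homomorphism $G'\to\Z/p\Z$ kills $Z$. By \eqref{comm}, $Z$ contains $P_s$ for all but at most $n!$ lines $s\in\mathcal S$. So the number of generators of $G/Z$, and hence of $G'/Z$, is bounded in terms of $n$. This proves (AS).

If $s\in\mathcal S$, the group $V_s$ is a Galois group over $KE_s$. If $s\notin\mathcal S$, then \eqref{comm} with $T'=T_s$ shows that $KE_s$ has no Artin-Schreier extension. So the set $\Sigma$ of those $\gamma\in\Gamma$ which generate a line of $\mathcal S$ is definable in $K$.

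Now take distinct basis vectors $a_{ij}$ and $c_f$ of $\Gamma$, where $i,j\in\mathbf N$ and $f$ runs through the finite sequences of natural numbers. Let $\mathcal S$ consist of the lines generated by the $c_f$ and by the $c_f+a_{i,f(i)}$. Modulo $\ell\Gamma$, the solutions of ``$x\in\Sigma$ and $x+a_{ij}\in\Sigma$'' are the $c_f$ and the $-c_f-a_{ij}$ with $f(i)=j$. For fixed $i$ these sets are pairwise disjoint, and every finite path is consistent. So $K$ has \TP\ in its value group.
\end{example}

\section{Conclusion}
For a henselian field of positive characteristic, defect is not in itself an obstruction to \NTP. Apart from the complexity of the residue field, only two things can go wrong. A finite extension of a saturated model may have infinitely many Artin-Schreier extensions. Or the wild extensions may be spread over infinitely many tame ones, as in example \ref{wild}, and define new subsets of the residue field or of the value group. Bounded wild ramification excludes both.

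Two problems are not treated here. The first is to describe by explicit predicates the structure induced on $k$ and $vK$ when the wild ramification is unbounded; proposition \ref{elem} indicates that it is governed by the action of $G$ on initial forms and by the subgroups $P_H$. The second is the classification in mixed characteristic, where the use of Frobenius in section \ref{ram} must be replaced and finitely ramified fields must also be taken into account (see \cite{Bo}).

\section{Appendix: On the henselian ring of the disc}
We prove lemma \ref{weier}. Let $h\in R$ have no zero in $\m$. It belongs to a subring $S\subset R$ which is the local ring of an \'etale $\Oo[z]$-algebra at a point above $(\m,z)$. The ring $S$ is a normal domain, flat and essentially of finite presentation over $\Oo$, and $S/\m S$ is a discrete valuation ring. By \cite{EGA}, 11.3.7, multiplication by any $g\in S\setminus\m S$ is injective on $S$ with $\Oo$-flat cokernel. In particular it is injective on $S/cS$ for all $c\in\Oo$.

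The localization of $S$ at $\m S$ is local-\'etale over the ring of the Gauss valuation of $\ol K(z)$, so it is a valuation ring with value group $v\ol K$. Hence $hg=cg_1$ for some non zero $c\in\Oo$ and some $g,g_1\in S\setminus\m S$. By what precedes, $h=ch_1$ with $h_1\in S$, and $h_1\notin\m S$ since $h_1g=g_1$.

Suppose that $h_1$ is not a unit. Then $S/h_1S$ is a non zero flat $\Oo$-algebra, so $h_1$ lies in a prime ideal $\mathfrak q$ of $S$ with $\mathfrak q\cap\Oo=0$. Since $S\otimes_\Oo\ol K$ is a localization of the ring of a curve over $\ol K$ and $\mathfrak q\neq0$, the quotient $S/\mathfrak q$ is a subring of $\ol K$. It is local and dominates $\Oo$, so it equals $\Oo$. The resulting local homomorphism $S\to\Oo$ is the evaluation at the image $a\in\m$ of $z$, and it kills $h$. This contradiction shows that $h_1$ is a unit.\qed

\begin{thebibliography}{99}
\bibitem{AB} S. Anscombe and B. Boissonneau, Elimination results for tame fields with finite residue fields. \textit{arXiv:2604.26129}.
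\bibitem{AJ} S. Anscombe and F. Jahnke, Characterizing NIP henselian fields. \textit{J. London Math. Soc.} \textbf{109} (2024).
\bibitem{Ax} J. Ax, Zeros of polynomials over local fields. The Galois action. \textit{J. of Algebra} \textbf{15} (1970), 417-428.
\bibitem{Bo} B. Boissonneau, Artin-Schreier extensions and combinatorial complexity in henselian valued fields. \textit{arXiv:2108.12678}.
\bibitem{Cha} Z. Chatzidakis, Simplicity and independence for pseudo-algebraically closed fields. In \textit{Models and computability}, London Math. Soc. Lecture Notes No. 259, 1999, 41-61.
\bibitem{CP} Z. Chatzidakis and A. Pillay, Generic structures and simple theories. \textit{Ann. Pure Appl. Logic} \textbf{95} (1998), 71-92.
\bibitem{CR} Z. Chatzidakis and N. Ramsey, Measures on perfect $e$-free PAC fields. \textit{Model Theory} \textbf{2} (2023).
\bibitem{Ch} A. Chernikov, Theories without the tree property of the second kind. \textit{Ann. Pure Appl. Logic} \textbf{165} (2014), 695-723.
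\bibitem{CH} A. Chernikov and M. Hils, Valued difference fields and \NTP. \textit{Israel J. Math.} \textbf{204} (2014), 299-327.
\bibitem{CKS} A. Chernikov, I. Kaplan and P. Simon, Groups and fields with \NTP. \textit{Proc. Amer. Math. Soc.} \textbf{143} (2015), 395-406.
\bibitem{Du} A. Ducros, Toute forme mod\'er\'ement ramifi\'ee d'un polydisque ouvert est triviale. \textit{Math. Z.} \textbf{273} (2013), 331-353.
\bibitem{DL} A. Ducros and F. Loeser, Nash structure of curves over a valued field and tame henselian rationality. \textit{arXiv:2608.00659}.
\bibitem{EP} A. J. Engler and A. Prestel, \textit{Valued fields}. Springer 2005.
\bibitem{EGA} A. Grothendieck and J. Dieudonn\'e, \textit{\'El\'ements de G\'eom\'etrie Alg\'ebrique, Chap. IV, troisi\`eme partie}. Pub. Math. IHES No. 28, 1966.
\bibitem{GS} Y. Gurevich and P. H. Schmitt, The theory of ordered abelian groups does not have the independence property. \textit{Trans. Amer. Math. Soc.} \textbf{284} (1984), 171-182.
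\bibitem{Ho} W. Hodges, \textit{Model theory}. Cambridge University Press 1993.
\bibitem{JK} F. Jahnke and K. Kartas, Beyond the Fontaine-Wintenberger theorem. \textit{J. Amer. Math. Soc.} \textbf{38} (2025).
\bibitem{JaKi} M. Jarden and U. Kiehne, The elementary theory of algebraic fields of finite corank. \textit{Invent. Math.} \textbf{30} (1975), 275-294.
\bibitem{Ku1} F.-V. Kuhlmann, The algebra and model theory of tame valued fields. \textit{J. reine angew. Math.} \textbf{719} (2016), 1-43.
\bibitem{Ku2} F.-V. Kuhlmann, Elimination of ramification II: Henselian rationality. \textit{Israel J. Math.} \textbf{234} (2019), 927-958.
\bibitem{Ku3} F.-V. Kuhlmann, Valued fields with finitely many defect extensions of prime degree. \textit{J. Algebra Appl.} \textbf{21} (2022). \textit{arXiv:2101.04707}.
\bibitem{KR} F.-V. Kuhlmann and A. Rzepka, The valuation theory of deeply ramified fields and its connection with defect extensions. \textit{Trans. Amer. Math. Soc.} \textbf{376} (2023), 2693-2738.
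\bibitem{Mo} S. Montenegro, Pseudo real closed fields, pseudo $p$-adically closed fields and \NTP. \textit{Ann. Pure Appl. Logic} \textbf{168} (2017), 191-232.
\bibitem{Sh} S. Shelah, Dependent first order theories, continued. \textit{Israel J. Math.} \textbf{173} (2009), 1-60.
\bibitem{Ta} J. Tate, $p$-divisible groups. In \textit{Proceedings of a Conference on Local Fields (Driebergen, 1966)}, Springer 1967, 158-183.
\bibitem{Te1} M. Temkin, Stable modification of relative curves. \textit{J. Algebraic Geom.} \textbf{19} (2010), 603-677.
\bibitem{Te2} M. Temkin, Inseparable local uniformization. \textit{J. of Algebra} \textbf{373} (2013), 65-119.
\end{thebibliography}
\end{document}
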